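\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\wW}{\mathcal{W}}
\newcommand{\xX}{\mathcal{X}}
\newcommand{\yY}{\mathcal{Y}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Tot}{\operatorname{Tot}}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}

\begin{document}

\title{The genus of curves on very general surfaces in threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Coskun and Riedl proved the algebraic hyperbolicity of very general surfaces $X$ in several threefolds by showing that $2g(C)-2\geq K_X\cdot C$ up to an error proportional to $\deg C$. We divide this error by the degree of $X$. The resulting bound holds in every smooth projective threefold, apart from explicitly described curves, and its order is optimal for $\PP^1\times\PP^1\times\PP^1$ in every hyperbolic multidegree. For $\PP^3$ we obtain an error of strictly smaller order.
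\end{abstract}

\maketitle

\section{Introduction}

A complex projective surface $X$ is \emph{algebraically hyperbolic} when $(2g(C)-2)/\deg C$ is bounded below by a positive constant as $C$ runs over the integral curves in $X$. Here $g(C)$ is the geometric genus. Extending work of Haase and Ilten \cite{HI}, Coskun and Riedl \cite[Theorem 1.1]{CR2} determined which very general surfaces in $\PP^1\times\PP^1\times\PP^1$, $\PP^2\times\PP^1$, $\bF_e\times\PP^1$ and the blowup of $\PP^3$ at a point have this property. In this paper we ask how large the constant is.

Their classification rests on the inequality \cite[Theorem 1.2]{CR2}
\begin{equation}\label{eq-CR}
2g(C)-2\ \geq\ K_X\cdot C-\max_i\,(L_i\cdot C).
\end{equation}
It holds when the ambient threefold has a dense orbit that meets $C$ and the $L_i$ form a section-dominating collection of line bundles. The error term does not shrink as the degree of $X$ grows. We replace it by one that does.

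\begin{theorem}\label{thm-examples}
Let $X$ be a very general surface of class $\eE$ in a threefold $A$, where $A$, $\eE$ and $m$ are as follows.
\begin{enumerate}
\item $A=\PP^1\times\PP^1\times\PP^1$, $\eE$ has multidegree $2\leq a_1\leq a_2\leq a_3$, and $m=a_1a_2$.
\item $A=\PP^2\times\PP^1$, $\eE$ has bidegree $(a,b)$ with $a\geq3$, $b\geq 2$, and $m=a\min(a,b)$.
\item $A$ is the blowup of $\PP^3$ at a point with exceptional divisor $E$, $\eE=aH-bE$ with $a>b>0$, and $m=\min(a-b,b)^2$.
\item $A=\bF_e\times\PP^1$, $\eE=a_1E+a_2F+a_3H$ is ample, and $m=\min(a_1,a_2-ea_1,a_3)^2$. Here $E$, $F$, $H$ are the pullbacks of the negative section, the ruling and $\OO_{\PP^1}(1)$.
\end{enumerate}
There is a constant $c$ depending only on $A$ such that every integral curve $C\subset X$, not contained in $E$ in cases (3) and (4), satisfies
$$2g(C)-2\ \geq\ K_X\cdot C-\frac{c}{m}\,\eE\cdot C .$$
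In case (1), and in case (2) with $b\geq a$, this fails for every $\eE$ if $c<1$.
\end{theorem}

If $\eE$ is $d$ times a fixed ample class, the error is $O(\deg C/d)$, whereas in \eqref{eq-CR} it has order $\deg C$.

Theorem \ref{thm-examples} follows from a result that needs no group action. Let $A$ be a smooth projective threefold with ample line bundles $H$ and $\eE$. Set
$$m(\eE)=\inf_S\frac{\eE^2\cdot S}{H^2\cdot S},$$
where $S$ runs over the integral surfaces in $A$. Thus $m(\eE)\geq d^2$ if $\eE-dH$ is nef. We call $S$ \emph{$\eE$-negative} if $(K_{\tilde S}-\phi^*K_A)\cdot\phi^*\eE<0$, where $\phi:\tilde S\to A$ is a resolution of $S$. A vector field on $A$ that is not tangent to $S$ gives a nonzero section of $K_{\tilde S}-\phi^*K_A$. Hence, if $A$ has a dense orbit, every $\eE$-negative surface lies in its complement.

\begin{theorem}\label{thm-main}
Let $A$ be a smooth complex projective threefold, and let $H_1,\dots,H_\rho$ be globally generated line bundles whose sum $H$ is very ample. There is an integer $a_0$ with the following property. Let $\eE=\sum a_iH_i$ with all $a_i\geq a_0$, and let $X\in|\eE|$ be very general. Then every integral curve $C\subset X$ either equals $X\cap S$ for an $\eE$-negative surface $S$, or satisfies
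$$2g(C)-2\ \geq\ K_X\cdot C-10^9\,\frac{\eE\cdot C}{m(\eE)} .$$
\end{theorem}

The exceptions cannot be omitted (see \S\ref{sub-other}). The curves showing that the order of the error is optimal are nodal fibers of a map $A\to\PP^1$. Projective space has no such map, and there we can do better.

\begin{theorem}\label{thm-P3}
There is an absolute constant $c$ such that every integral curve $C$ on a very general surface of degree $d$ in $\PP^3$ satisfies
$$2g(C)-2\ \geq\ \bigl(d-4-c\,d^{-13/12}\bigr)\deg C .$$
\end{theorem}

In $\PP^3$, the coefficient $d-5$ goes back to Clemens \cite{Cl} and Xu \cite{Xu}, and Coskun and Riedl \cite{CR1} raised it to $d-5+1/d$. The method behind \eqref{eq-CR} has since been applied to many other varieties, for instance in \cite{Ro,MY,Seo,LZ}. We know of no bound in this literature whose error is $o(\deg C)$ as $d\to\infty$. Inequalities with main term $K_X\cdot C$ are suggested by Vojta's conjectures. Guo, Hou and Xie \cite[Theorem 1.3]{GHX} prove one for curves of genus at most one on any surface. For unbounded genus, Shimura curves give counterexamples on special surfaces \cite{ACG}. Our constants are large, so the theorems say something new only in high degree. We do not determine the best constant in Theorem \ref{thm-examples} or the best exponent in Theorem \ref{thm-P3}.

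We start from the deformation argument of Clemens, Ein \cite{Ein} and Voisin \cite{Vo}, in the form given in \cite{CR2}. It maps a Lazarsfeld--Mukai bundle to the normal sheaf of $C$. If that sheaf is too negative, we show that the normal bundle of $C$ in $A$ is very unstable. Projective duality then integrates the destabilizing direction to an algebraic surface containing $C$, and the Hodge index theorem on this surface gives the bound. This step is related to Voisin's integrability argument and to the scrolls of \cite{CR1,CR2}. We also use degenerations to reducible surfaces, as Chen does in \cite{Ch}, Koll\'ar's degeneration to generic projections \cite{Ko}, and Viehweg's fiber product trick \cite{Vi}.

\subsection*{Organization of the paper}
In \S\ref{sec-prelim} we fix the setup and prove a degeneration lemma. In \S\ref{sec-bound} we prove Theorem \ref{thm-main}. In \S\ref{sec-examples} we treat the examples and prove Theorems \ref{thm-examples} and \ref{thm-P3}.

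\section{Preliminaries}\label{sec-prelim}

We write line bundles additively and often omit pullbacks. For a globally generated line bundle $B$, let $M_B$ be the kernel of $H^0(B)\otimes\OO\to B$. The bundle $M_B(B)$ is globally generated, being a quotient of $\wedge^2H^0(B)\otimes\OO$. The \emph{slopes} of a bundle on a curve are its Harder--Narasimhan slopes. On a curve, a subsheaf of a trivial bundle has degree at most $0$, and a subsheaf of a globally generated bundle $R$ has degree at most $\deg R$. We also use that a class which is nef on one fiber of a projective family is nef on the very general fiber \cite[Proposition 1.4.14]{Laz}.

\subsection{Setup}\label{sub-setup}
Let $\eE$ be very ample on $A$, let $V=H^0(\eE)$, and let $\xX=\{(p,F):F(p)=0\}\subset A\times V$. This is the total space of $M_\eE$, so $T_\xX$ is an extension of $T_A$ by $M_\eE$.

Call an integral curve on a smooth $X\in|\eE|$ \emph{deficient} if $2g-2<K_X\cdot C$. The normal sheaf $N_f$ of its normalization $f$ has degree $2g-2-K_X\cdot C$, so a deficient curve does not move in $X$ with constant geometric genus. The pairs consisting of a surface and a deficient curve on it therefore form countably many irreducible families, each with finite fibers over $|\eE|$. Each dominant family sweeps out an irreducible divisor $\yY\subset\xX$ that is stable under scaling $F$. For very general $F$, every deficient curve on $X=\{F=0\}$ is a component of the fiber of such a $\yY$.

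Fix $\yY$, a resolution $\tilde\yY$ and a very general $F$. Let $C$ be a connected component of the fiber of $\tilde\yY$ over $F$, and let $f:C\to X$ be the natural map. As in \cite[\S2]{CR2}, we have $N_f=f^*T_\xX/T_{\tilde\yY}|_C$.

If $\yY$ does not dominate $A$, it is the preimage of a surface $S\subset A$. Then $f(C)=X\cap S$ by Bertini's theorem, and $S$ is $\eE$-negative by adjunction on $\tilde S$.

Suppose that $\yY$ dominates $A$. Let $\bar\gG$ be the quotient of $f^*T_A\oplus(V\otimes\OO_C)$ by the saturation of $T_{\tilde\yY}|_C$. It is a quotient of $f^*T_A$ and an extension of $f^*\eE$ by $N_f/\text{torsion}$. By dominance, the natural map $\sigma:V\otimes\OO_C\to\bar\gG$ is generically surjective. Let $\gG$ be its image and let $N=\sigma(f^*M_\eE)$. We obtain
$$0\to N\to\gG\to f^*\eE\to0,$$
where $N$ is a line bundle and $V\otimes\OO_C\to\gG\to f^*\eE$ is evaluation. Set $\nu=-\deg N$. Then
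$$0<K_X\cdot C-(2g(C)-2)\leq\nu,$$
so our task is to bound $\nu$ from above.

\subsection{Two consequences of Kodaira vanishing}

\begin{lemma}\label{lem-gg}
If $B-K_A-4H$ is ample, then $M_B(H)$ is globally generated.
\end{lemma}
\begin{proof}
The bundle $B-H$ is $0$-regular. Hence the module $\bigoplus_{j\geq0}H^0(B+(j-1)H)$ over $\operatorname{Sym}H^0(H)$ is generated in degree $0$ with relations in degree $1$. Its quotient by the ideal of a point $p\in A$ is a rank one module over $\CC[x]$ with a linear presentation, so it is one-dimensional in degree $1$. This says that $M_H\otimes H^0(B-H)\to M_B$ is surjective at $p$.
\end{proof}

\begin{lemma}\label{lem-koszul}
Let $B$ be nef with $B-K_A$ ample. Let $P_1,\dots,P_r\in H^0(B)$ cut out a scheme $W$ of codimension $r$, empty if $r=4$.
\begin{enumerate}
\item If $r=2$, each integral curve $\Gamma\subset W$ has $g(\Gamma)-1\leq(K_A+2B+H)\cdot\Gamma$.
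\item If $r=3$, then $W$ imposes independent conditions on $H^0(5B)$.
\item If $r=4$, then $H^0(5B)=\sum P_iH^0(4B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The terms of the Koszul complex twisted by $5B$ have no higher cohomology, which gives (2) and (3). Similarly, if $r=2$, then $H^1(W,K_A+2B+H)=0$. The same vanishing follows on $\Gamma$, and Riemann--Roch gives (1).
\end{proof}

\subsection{Families of curves of low genus}
From now until the end of \S\ref{sec-bound}, we are in the situation of Theorem \ref{thm-main}. Put $n=36\cdot1400$ and
$$L_0=\sum\lfloor a_i/n\rfloor H_i,\qquad L=36L_0=\sum\ell_iH_i .$$
Then $\eE-1400L$ is a nonnegative combination of the $H_i$. Fix $\kappa\geq1$ with $T_A(\kappa H)$ globally generated. Take $a_0$ so large that $\lfloor a_i/n\rfloor\geq\max(5,\rho)$ and both classes $L_0\pm K_A-(\kappa+4)H$ are ample.

Splitting each $a_i$ into $n/5$ nearly equal parts, we write $\eE=\sum L_\alpha$, where $L_\alpha-5L_0$ and $6L_0-L_\alpha$ are nonnegative combinations of the $H_i$. Let $w+1$ be the least number of conditions that a surface in $A$ imposes on $H^0(L_0)$.

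\begin{lemma}\label{lem-w}
We have $w\geq m(\eE)/8n^2$. A very general $X_\alpha\in|L_\alpha|$ contains no curve of geometric genus at most $2w$.
\end{lemma}
\begin{proof}
Let $S$ be an integral surface. Expanding $\eE^2\cdot S\geq m(\eE)H^2\cdot S$, we find $i,k$ with $H_i\cdot H_k\cdot S>0$ and $a_ia_k\geq m(\eE)$. If $i\neq k$, general pencils in $|H_i|$ and $|H_k|$ map $S$ dominantly to $\PP^1\times\PP^1$. If $i=k$, a general net maps $S$ onto $\PP^2$. Counting monomials, we see that $S$ imposes at least $1+\frac12\lfloor a_i/n\rfloor\lfloor a_k/n\rfloor$ conditions. This proves the first claim.

Every integral curve $\Gamma\subset X_\alpha$ satisfies
\begin{equation}\label{eq-ein}
2g(\Gamma)-2\geq(K_A+5L_0-\kappa H)\cdot\Gamma\geq4L_0\cdot\Gamma .
\end{equation}
This is clear unless $\Gamma$ is deficient. In that case \S\ref{sub-setup}, applied to $L_\alpha$, shows that $N_f/\text{torsion}$ receives a nonzero map from $M_{L_\alpha}$ or from $T_A$. So its degree is at least $-\kappa H\cdot\Gamma$, by Lemma \ref{lem-gg} and the choice of $\kappa$.

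Suppose $\Gamma$ imposes at most $w$ conditions on $H^0(L_0)$. Then the sections vanishing on $\Gamma$ have no common surface, so two of them cut out a curve. Lemma \ref{lem-koszul}(1) and \eqref{eq-ein} give $(L_0-K_A-(\kappa+2)H)\cdot\Gamma\leq0$, which is false. Hence $w+1\leq h^0(L_0|_\Gamma)\leq L_0\cdot\Gamma+1$, and \eqref{eq-ein} gives $g(\Gamma)>2w$.
\end{proof}

\begin{lemma}\label{lem-degen}
Let $X\in|\eE|$ be very general and let $f:C\to X$ be any map from a smooth projective curve. Let $\Sigma\subset C\times A$ be an integral surface containing the graph of $f$. If all components of the general fiber of $\Sigma\to C$ have geometric genus at most $2w$, then $\Sigma\cdot L^2\geq6\deg f^*L$.
\end{lemma}
\begin{proof}
Embed $A$ by $L$ and consider the Chow variety of $1$-cycles of a fixed degree. Its hyperplane class $\chi$ has degree $\Sigma\cdot L^2$ on a one-parameter family $\Sigma$. The cycles all of whose components have geometric genus at most $2w$ form a closed subset, since the genus of a component cannot go up under specialization. Let $\mathcal P$ be the projective scheme of pairs $(\Gamma,p)$, where $\Gamma$ is such a cycle and $p$ lies on its support. It suffices to show that $\chi-6L$ is nef on the locus $p\in X$. We may specialize $X$ to $\bigcup X_\alpha$.

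A curve in the locus $p\in X_\alpha$ gives a map $f:C\to X_\alpha$ and an effective $2$-cycle $\Sigma$ on $C\times A$ containing its graph. By Lemma \ref{lem-w}, $\Sigma$ meets $C\times X_\alpha$ properly. The intersection contains the graph, so $\deg f^*L\leq\Sigma\cdot L_\alpha\cdot L\leq\frac16\Sigma\cdot L^2$.
\end{proof}

\section{Bounding the genus of curves}\label{sec-bound}

Let $f:C\to X$ be as in \S\ref{sub-setup}, with $\yY$ dominating $A$. Let $\Delta\subset C\times A$ be the graph of $f$, and set
$$s=\eE\cdot C,\qquad t=L\cdot C,\qquad\tau=\nu/4 .$$
Then $s\geq1400t$. By Lemma \ref{lem-gg}, $\nu\leq H\cdot C\leq t/(36\rho)$.

\subsection{Base loci}
Let $I_B\subset f^*M_B$ be the largest subbundle with all slopes at least $-\tau$. The quotient has slopes less than $-\tau$, and $\deg I_B\leq0$. Hence
\begin{equation}\label{eq-HN}
\deg I_B\geq-B\cdot C,\qquad h^0(B)-\rk I_B\leq\frac{B\cdot C}{\tau}+1,\qquad I_B\cdot H^0(B')\subset I_{B+B'} .
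\end{equation}
For $x\in C$, the fiber $(I_B)_x$ is a linear system on $A$ with a base point at $f(x)$. Let $\mathfrak a\subset\OO_{C\times A}$ be the ideal generated by $I_{5L}$.

\begin{proposition}\label{prop-cases}
One of the following holds.
\begin{enumerate}
\item For general $x$, the base locus of $(I_L)_x$ contains a surface.
\item There is an integral surface $\Sigma\subset C\times A$ containing $\Delta$ with $\Sigma\cdot L^2\leq5t$, such that each component $\Gamma$ of a general fiber $\Sigma_x$ contains $f(x)$ and satisfies
$$L\cdot\Gamma\leq5t/\tau+1,\qquad 2w<g(\Gamma)\leq3L\cdot\Gamma+1 .$$
\item The graph $\Delta$ is an irreducible component of the zero locus of $\mathfrak a$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose (1) and (3) fail. For general $x$, two sections $P_1,P_2\in(I_L)_x$ cut out a curve $W$, which contains the base locus of $(I_{5L})_x$. So $\Delta$ lies in a two-dimensional component $\Sigma$ of the zero locus of $\mathfrak a$. Monodromy permutes the components $\Gamma$ of $\Sigma_x$ transitively, so they all contain $f(x)$ and have the same genus.

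The upper bound on $g(\Gamma)$ follows from Lemma \ref{lem-koszul}(1). A general member of $|L|$ meets $\Gamma$ in $L\cdot\Gamma$ points, which impose independent conditions on $H^0(5L)$ by Lemma \ref{lem-koszul}(2). With \eqref{eq-HN}, this bounds $L\cdot\Gamma$.

Choose general $G_1,G_2\in H^0(L)$, and let $R$ be the quotient of $H^0(5L)$ by their multiples. They have no common zero on $W$, so $I_{5L}\to R\otimes\OO_C$ is generically surjective by Lemma \ref{lem-koszul}(3). Its image has degree at least $\deg I_{5L}\geq-5t$, so its cokernel has length at most $5t$.

On the other hand, $G_1$ and $G_2$ have $\Sigma\cdot L^2$ common zeros on $\Sigma$. These lie over distinct points of $C$, because pairs of points in a common fiber form a three-dimensional family and each pair imposes four conditions on $(G_1,G_2)$. The cokernel is nonzero at each of these points of $C$. Hence $\Sigma\cdot L^2\leq5t$, and Lemma \ref{lem-degen} forces $g(\Gamma)>2w$.
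\end{proof}

\subsection{An isolated base point}
In this subsection and the next, we assume that case (3) holds.

Suppose we are given a line bundle quotient $\Lambda$ of $\gG$, and let $\mu:V\otimes\OO_C\to\Lambda$ be the induced surjection. Call $B=\sum b_iH_i$ \emph{small} if $0\leq b_i\leq16\ell_i$ for all $i$. For small $B$, let $\aA_B$ and $R_B$ be the kernel and image of
$$H^0(B)\otimes\OO_C\to H^0(\eE-B)^\vee\otimes\Lambda,\qquad P\mapsto\bigl(G\mapsto\mu(PG)\bigr).$$
We say that a small $B$ is \emph{separating} if $\aA_B\not\subset f^*M_B$.

\begin{proposition}\label{prop-unstable}
The bundle $\gG$ is unstable. Its destabilizing quotient $\Lambda$ satisfies $\delta:=\deg\Lambda+\nu\leq50t$, and $16L$ is separating for $\Lambda$.
\end{proposition}
\begin{proof}
We use the standard properties of multiplier ideals in \cite[\S\S9.4--9.5]{Laz}. Let $\xi\leq3$ be the log canonical threshold of $\mathfrak a$ at the generic point of $\Delta$, and let $\JJ=\JJ(\mathfrak a^\xi)$. Then $\JJ\subset\II_\Delta$, with equality at the generic point of $\Delta$. Let $\pi$ denote projection to $C$ and let $\Phi$ be the class of a fiber.

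On a log resolution where $\mathfrak a$ becomes $\OO(-E)$, the bundle $5L-E$ is a quotient of the pullback of $I_{5L}$. So $5L-E+\tau\Phi$ is nef. For $B=16L$ or $B=\eE$, Nadel vanishing gives
$$H^i\bigl(\JJ\otimes((K_C+\Xi)\boxtimes B)\bigr)=0\qquad(i>0)$$
for every line bundle $\Xi$ on $C$ of degree greater than $3\tau$. Hence $R^1\pi_*\JJ(B)=0$ and, by Serre duality,
\begin{equation}\label{eq-nomap}
\pi_*\JJ(B)\text{ has no nonzero map to a line bundle of degree less than }-3\tau .
\end{equation}

The image of $\JJ$ in $\II_\Delta/\II_\Delta^2=f^*\Omega_A$ has rank $3$. Write its determinant as $f^*K_A(-D_1)$, with $D_1$ effective. To bound $D_1$, work on $C\times A^3$, and use subscripts for pullback by the three maps to $C\times A$. By subadditivity, $\JJ^{(3)}=\JJ((\mathfrak a_1\mathfrak a_2\mathfrak a_3)^\xi)$ lies in $\JJ_1\JJ_2\JJ_3$. Taking leading terms along the graph of $(f,f,f)$ and then the wedge product gives a map
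$$\pi_*\bigl(\JJ^{(3)}\otimes(16L)^{\boxtimes3}\bigr)\to f^*(K_A+48L)(-D_1).$$
This map is nonzero: over a general $x$, the ideal $\JJ^{(3)}$ restricts to the exterior product of three copies of $\JJ_x=\JJ(\mathfrak a_x^\xi)$, and $\JJ_x(16L)$ is globally generated by Castelnuovo--Mumford regularity. The proof of \eqref{eq-nomap} applies to the source, with $9\tau$ in place of $3\tau$. Therefore
$$\deg D_1\leq K_A\cdot C+48t+9\tau\leq50t .$$

Let $\JJ'=(\JJ:\II_\Delta)$, and write its image in $\OO_\Delta$ as $\OO(-D_0)$. If three local sections of $\JJ$ are expressed in terms of three generators of $\II_\Delta$, the determinant of the coefficients lies in $\JJ'$ by Cramer's rule. Thus $D_0\leq D_1$. Since $R^1\pi_*\JJ(B)=0$, the quotient $\pi_*\JJ'(B)/\pi_*\JJ(B)$ has rank one, and evaluation maps it onto $f^*B(-D_0)$.

As $\deg N=-4\tau$, \eqref{eq-nomap} shows that $\sigma$ kills $\pi_*\JJ(\eE)\subset f^*M_\eE$. Hence $\sigma(\pi_*\JJ'(\eE))$ is a rank one subsheaf of $\gG$ of degree at least $s-50t$. Since $\deg\gG=s-\nu$, its saturation destabilizes $\gG$, and $\deg\Lambda\leq50t-\nu$. Finally, $\mu$ kills $\pi_*\JJ'(\eE)$, so $\aA_{16L}$ contains $\pi_*\JJ'(16L)$. The latter does not lie in $f^*M_{16L}$.
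\end{proof}

From now on $\Lambda$ is the destabilizing quotient. The subbundle $N$ has negative degree, so it injects into $\Lambda$. Thus $N=\Lambda(-D)$ for an effective divisor $D$ of degree $\delta$. Note that $\delta\geq\nu>0$, because $\Lambda$ is globally generated.

\begin{lemma}\label{lem-pencil}
If $B$ is small, then $\deg R_B+\nu\rk R_B\leq\delta$. If $H_i\cdot C>0$ and $jH_i$ is small but not separating, then $\delta\geq(j+1)\min(\nu,H_i\cdot C)$.
\end{lemma}
\begin{proof}
Let $R'=R_B\cap(H^0(\eE-B)^\vee\otimes N)$. It has degree at most $-\nu\rk R_B$ and contains the image of $f^*M_B$. So $R_B/R'$ is a quotient of $f^*B|_D$ and has length at most $\delta$. This proves the first claim.

Let $B=jH_i$, and choose a two-dimensional subspace $W\subset H^0(H_i)$ generating $f^*H_i$. The kernel $K$ of $\operatorname{Sym}^jW\otimes\OO_C\to R_B$ has rank at least $j+1-\rk R_B$ and degree at least $-\deg R_B$. If $B$ is not separating, then $K$ lies in the kernel of $\operatorname{Sym}^jW\otimes\OO_C\to f^*B$, which is $f^*(-H_i)^{\oplus j}$. Hence $\deg R_B\geq(H_i\cdot C)\rk K$, and the second claim follows from the first.
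\end{proof}

\subsection{An auxiliary surface}
On a smooth projective surface containing an integral curve $C$ with $C^2>0$, any two nef classes satisfy
\begin{equation}\label{eq-hodge}
\alpha\cdot\beta\leq\frac{2(\alpha\cdot C)(\beta\cdot C)}{C^2}.
\end{equation}
This follows from $\alpha^2,\beta^2\geq0$ and the Cauchy--Schwarz inequality on the negative definite space $C^\perp$.

\begin{proposition}\label{prop-surface}
There is a smooth projective surface $S\supset C$ with a morphism $S\to A$ extending $f$ such that, on $S$, we have $C^2\geq s-132t$ and
$$\delta\leq4\,H\cdot B\qquad\text{for every separating }B .$$
\end{proposition}
\begin{proof}
\textbf{Step 1: the dual variety.} Since $F$ is very general, the relative Harder--Narasimhan filtration extends $\mu$ to a dense open subset of $\yY$. It assigns to $(p,F)$ a functional $\mu\in V^\vee$, up to scale. Let $\Theta$ be the closure of the set of pairs $(p,[\mu])$. At a general point $\theta=(p,[\mu])$, let $\wW_\theta\subset V$ be the annihilator of the affine tangent space to the fiber $\Theta_p$. Its dimension is $\dim V-\dim\Theta+2$. We make two claims.
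\begin{enumerate}
\item[(a)] If a general $(p,F)\in\yY$ maps to $\theta$, then $F\in\wW_\theta$.
\item[(b)] If $B$ is small, $P\in H^0(B)$ and $\mu(P\cdot H^0(\eE-B))=0$, then $P^2\cdot H^0(\eE-2B)\subset\wW_\theta$.
\end{enumerate}

By the definition of $\sigma$, the functional $\mu$ kills the tangent space of the fiber $\yY_p$ at $F$. As $\yY_p$ is a cone, $\mu(F)=0$. Differentiating along an arc in $\yY_p$ gives $\dot\mu(F)=-\mu(\dot F)=0$, and (a) follows by generic smoothness. For (b), the space of such $P$ has constant dimension near $\theta$, so $P$ extends along any arc in $\Theta_p$. Differentiating $\mu(P^2G)=0$ gives $\dot\mu(P^2G)=-2\mu(P\dot PG)=0$.

Replace $\Theta$ by a smooth projective model on which $\wW$, and $\aA_B$ for each small $B$, extend to subbundles of the trivial bundles. The tautological quotient $V\otimes\OO_\Theta\to\Lambda$ and the quotients $R_B$ restrict on $C$ to the bundles of the same names. Since $16L$ is separating, (b) shows that evaluation $\wW\to\eE$ is nonzero. The map $M_\eE\to\Lambda$ is also nonzero. After blowing up further, their images are $\eE(-Z)$ and $\Lambda(-Z')$ for effective divisors $Z$ and $Z'$.

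Let $T_B=\det R_B$, which is globally generated. We claim that
\begin{equation}\label{eq-Z}
2(B+T_B)-Z\text{ is effective if $B$ is separating.}
\end{equation}
The bundle $\aA_B(T_B)$ is globally generated, being a quotient of $\wedge^{\rk R_B+1}H^0(B)\otimes\OO$. Choose a section $P$ of it whose value $\bar P\in H^0(\Theta,B+T_B)$ is nonzero. By (b), $\bar P^2G$ vanishes on $Z$ for all $G\in H^0(\eE-2B)$. These $G$ have no common zero, which proves \eqref{eq-Z}.

\textbf{Step 2: the surface.} Let $\wW'$ be the kernel of $\wW\to\eE(-Z)$. By (a), the rational map $(p,F)\mapsto(\theta,F)$ sends $\yY$ generically injectively into the total space $\Tot\wW'$. Both varieties have dimension $\dim V+1$, so $\Tot\wW'$ is a resolution of $\yY$.

The fiber of $\Tot\wW\to V$ over $F$ is smooth and projective of dimension two. Let $S$ be its component containing $C$. The fiber of $\Tot\wW'$ cuts out on $S$ a smooth divisor of class $\eE-Z$, and $C$ is one of its components. As $F$ is general, the effective divisors found on $\Theta$ restrict to effective divisors on $S$ and on $C$.

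By \eqref{eq-Z} and Lemma \ref{lem-pencil}, $Z\cdot C\leq2(16t+\delta)\leq132t$. Hence $C^2\geq s-132t\geq1268t$. Any other component of the smooth divisor would be disjoint from $C$ and, by monodromy, would have the same self-intersection. The Hodge index theorem excludes this. So $C\sim\eE-Z$ on $S$.

\textbf{Step 3: the inequality.} We compute on $S$. The class $U=\Lambda-Z'+H$ is a quotient of $M_\eE(H)$, so it is nef. The bundle $\Lambda-Z'$ restricts to $N$ on $C$. On the scheme $Z'$, the surjection $V\otimes\OO\to\Lambda$ factors through $\eE$, so $\Lambda\cdot Z'=\eE\cdot Z'$. Therefore
$$-\nu=(\Lambda-Z')\cdot\eE-(U-H)\cdot Z\ \geq\ \Lambda\cdot C-\Lambda\cdot Z'-U\cdot Z .$$

The nef classes $\Lambda$, $H$, $U$ and $B$ have degree at most $50t$ on $C$. If $\alpha$ is one of them and $\beta$ is nef, then $\alpha\cdot\beta\leq\frac1{12}\beta\cdot C$ by \eqref{eq-hodge}. In particular,
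$$\Lambda\cdot Z'=\Lambda\cdot(\Lambda+H-U)\leq\Lambda\cdot(\Lambda+H)\leq\tfrac16\Lambda\cdot C .$$
It follows that $U\cdot Z\geq\nu+\frac56\Lambda\cdot C\geq\frac56\delta$. On the other hand, by \eqref{eq-Z} and Lemma \ref{lem-pencil},
$$U\cdot Z\leq2(\Lambda+H)\cdot B+2U\cdot T_B\leq2H\cdot B+\tfrac16\Lambda\cdot C+\tfrac16T_B\cdot C\leq2H\cdot B+\tfrac13\delta .$$
Together these give $\delta\leq4H\cdot B$.
\end{proof}

\begin{corollary}\label{cor-case3}
In case (3), we have $\nu\leq9s/m(\eE)$.
\end{corollary}
\begin{proof}
We first show that $\nu\leq8H^2$ on $S$. Suppose not. Put $h_i=H\cdot H_i$, so that $\sum h_i=H^2$, and consider only the indices with $h_i>0$. By \eqref{eq-hodge} and $H\cdot C\leq t/(36\rho)$, we have $h_i\leq(H_i\cdot C)/(16\rho)$. So the numbers $k_i=\min(\nu,H_i\cdot C)$ are positive, and
$$\sum\frac{h_i}{k_i}\leq\frac{H^2}{\nu}+\frac1{16}<\frac14 .$$

Proposition \ref{prop-surface} for $B=16L$ gives $\delta\leq64\sum\ell_ih_i$. Hence $\delta\leq16\ell_ik_i$ for some $i$, since otherwise $\delta\leq4\delta\sum h_i/k_i<\delta$. Let $j=\lfloor\delta/k_i\rfloor$. Then $jH_i$ is small, and it is separating by Lemma \ref{lem-pencil}. Applying Proposition \ref{prop-surface} again gives $\delta\leq4jh_i\leq4\delta h_i/k_i<\delta$, a contradiction.

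Thus $H^2\geq\nu/8>0$, so the image of $S$ in $A$ is a surface. By the definition of $m(\eE)$ and the Hodge index theorem, $m(\eE)H^2\leq\eE^2\leq s^2/C^2\leq\frac98s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By \S\ref{sub-setup}, it suffices to bound $\nu$ when $\yY$ dominates $A$. Corollary \ref{cor-case3} settles case (3) of Proposition \ref{prop-cases}. In case (1), \eqref{eq-HN} gives $w\leq t/\tau$. In case (2), we have $2w<15t/\tau+4\leq16t/\tau$. In both cases $\nu\leq32t/w$. By Lemma \ref{lem-w},
$$\nu\leq\frac{256\,n^2}{1400}\cdot\frac{s}{m(\eE)}<10^9\frac{s}{m(\eE)} .$$
\end{proof}

\section{Examples}\label{sec-examples}

\subsection{A very general surface in $\PP^1\times\PP^1\times\PP^1$ or $\PP^2\times\PP^1$}
Let $H_i$ be the pullback of the hyperplane class from the $i$th factor. These threefolds are homogeneous, so they have no $\eE$-negative surfaces. The $H_i$ span the effective cones, so $m(\eE)$ equals $a_1a_2$ and $a\min(a,b)$, respectively. We begin with the obstruction.

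\begin{lemma}\label{lem-nodal}
In cases (1) and (2) of Theorem \ref{thm-examples}, $X$ contains an integral curve with $2g(C)-2=K_X\cdot C-2$ and with $\eE\cdot C$ equal to $2a_1a_2$ and $a^2$, respectively.
\end{lemma}
\begin{proof}
The fibers of $X$ over the last factor form a general rational curve in $|\OO(a_1,a_2)|$ or $|\OO_{\PP^2}(a)|$. This curve meets the discriminant at a general point, which is an integral curve $C$ with one node. Since $C^2=0$, adjunction gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-examples}, cases (1) and (2)]
Lemma \ref{lem-nodal} gives the last assertion of the theorem. Theorem \ref{thm-main} gives the inequality when all the degrees are at least $a_0$.

For the remaining degrees, write $A=A'\times\PP^1$ and $\eE=R\boxtimes\OO(b)$, where $b=a_1$ in case (1). There is an exact sequence
$$0\to M_R\otimes H^0(\OO(b))\to M_\eE\to(R\boxtimes\OO(-1))^{\oplus b}\to0 .$$
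The equation of $X$ is a section of $M_\eE|_X$. Since $b\geq2$, the surface $X$ contains no fiber of $A\to A'$, so the image of this section in the last term vanishes nowhere. Hence $R\boxtimes\OO(-1)$ is globally generated on $X$.

The negative line bundle $N$ therefore receives a nonzero map from $M_R$. This bundle is a quotient of a sum of copies of $M_{H_2}$ and $M_{H_3}$ in case (1), and of $M_{H_1}$ in case (2). So $\nu\leq\eE\cdot C/a_2$ and $\nu\leq\eE\cdot C/a$, respectively. If some degree is less than $a_0$, this is at most $a_0\,\eE\cdot C/m$.
\end{proof}

\begin{corollary}
There is an absolute constant $c$ such that, if a very general $X\subset\PP^1\times\PP^1\times\PP^1$ of multidegree $a_1\leq a_2\leq a_3$ is algebraically hyperbolic, then
$$1-\frac{c}{a_1a_2}\ \leq\ \inf_{C\subset X}\frac{2g(C)-2}{K_X\cdot C}\ \leq\ 1-\frac1{a_1a_2}.$$
\end{corollary}
\begin{proof}
By \cite[Theorem 1.1]{CR2}, either $a_1\geq3$, or $a_1=2$ and $a_2\geq4$. In both cases $6K_X-\eE$ is nef on $X$; in the second we use that $a_2H_2+a_3H_3-H_1$ is nef on $X$, as shown above. Now apply Theorem \ref{thm-examples} and Lemma \ref{lem-nodal}.
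\end{proof}

\subsection{$\bF_e\times\PP^1$ and $\PP^3$ blown up at a point}\label{sub-other}
In both cases the automorphism group is transitive on $A\setminus E$, so only $E$ can be $\eE$-negative.

\begin{proof}[Proof of Theorem \ref{thm-examples}, cases (3) and (4)]
In the notation of that theorem, take for the $H_i$ the classes $H,H-E$ in case (3) and $E+eF,F,H$ in case (4). Then $m=d^2\leq m(\eE)$, where $d$ is the smallest coefficient of $\eE$. If $d\geq a_0$, apply Theorem \ref{thm-main}. Otherwise, since $M_\eE(\eE)$ is globally generated, $\nu\leq\eE\cdot C\leq a_0^2\,\eE\cdot C/m$.
\end{proof}

In case (3), the curve $C=X\cap E$ has $2g-2=K_X\cdot C-b$ and $\eE\cdot C=b^2$. Taking $a=2b$ large shows that it must be excluded.

\subsection{A very general surface in $\PP^3$}
Let $H=\OO(1)$, $\eE=\OO(d)$, $V_k=H^0(\OO(k))$ and $M_k=M_{\OO(k)}$. We may assume that $d$ is large.

\begin{lemma}\label{lem-nef}
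On a very general $X$, the twist of $M_d$ by $\frac{16}{\sqrt d}H$ is nef.
\end{lemma}
\begin{proof}
Let $q\geq3$, and let $\phi:\PP^2\to\PP^3$ be given by four general forms of degree $q$. The image has degree $q^2$ and ordinary singularities \cite[Chapter 4, \S6]{GH}, so the fibers of $\phi$ have length at most $3$.

The module $\mathfrak M=\bigoplus_{j\geq0}H^0(\OO_{\PP^2}(qj+2))$ is free over $\CC[x_0,x_1,x_2]$, with $q^2$ generators in degrees $0$, $1$ and $2$. Let $Q$ be its quotient by the $\CC[x_0,\dots,x_3]$-submodule generated by $\mathfrak M_0$. Then $Q$ has a presentation with $q^2$ generators and entries of degree at most $3$. It has finite length, because conics separate schemes of length $3$. Its Fitting ideal therefore contains four forms of degree $3q^2$ with no common zero, and so $Q_d=0$ for $d\geq12q^2$.

This says that $H^1(\phi^*M_d\otimes\OO_{\PP^2}(2))=0$. Also $H^2(\phi^*M_d\otimes\OO_{\PP^2}(1))=0$, so $\phi^*M_d\otimes\OO_{\PP^2}(3)$ is globally generated. Hence the twist of $M_d$ by $\frac3qH$ is nef on $\phi(\PP^2)$.

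It remains to write $d$ as a sum of $25$ squares, each asymptotic to $d/25$, since we can then specialize $X$ to a union of such surfaces. Let $r=\lfloor\sqrt d/5\rfloor-1$, and choose $r'\in\{r,r+1\}$ with $d-24r^2-r'^2$ even. By Lagrange's theorem this number is $2\sum_{i=1}^4y_i^2$ with $y_i=O(d^{1/4})$. Then $d=r'^2+16r^2+\sum_i\bigl((r+y_i)^2+(r-y_i)^2\bigr)$.
\end{proof}

Let $f:C\to X$ be as in \S\ref{sub-setup}. The connected group $GL_4$ permutes the countably many divisors $\yY$, so it preserves each of them. In particular, $\yY$ dominates $\PP^3$. Put $e=\deg C$ and $\tau_1=16e/\sqrt d$. By Lemma \ref{lem-nef}, $\nu\leq\tau_1$.

\begin{lemma}\label{lem-derivative}
If $f^*M_k$ has a nonzero subsheaf of slope at least $-\tau_1$, then $\dim V_k\geq\sqrt d/64$.
\end{lemma}
\begin{proof}
We may take $k$ minimal. Let $I\subset f^*M_k$ be the largest subbundle with all slopes at least $-\tau_1$. Let $T\subset f^*M_d$ be the kernel of $T_{\tilde\yY}|_C\to f^*T_{\PP^3}$. The quotient $f^*M_d/T$ is a rank one subsheaf of $N_f$, so it has negative degree. By Lemma \ref{lem-nef}, a rank $r$ quotient of $T$ has degree at least $-(r+1)\tau_1$. So the slopes of $T$ are at least $-2\tau_1$.

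By the relative Harder--Narasimhan filtration, $I$ extends to a neighborhood of $C$ in $\tilde\yY$, and by uniqueness the extension is $GL_4$-equivariant. Differentiating its sections gives an $\OO_C$-linear map $T\otimes I\to f^*M_k/I$. Let $I'\subset f^*M_k$ be the saturation of the preimage of the image. Its slopes are at least $-3\tau_1$. Hence the globally generated bundle $R=(V_k\otimes\OO_C)/I'$ has degree at most $3\tau_1\dim V_k$.

Let $x\in C$ be general, and let $y$ be a linear form vanishing at $f(x)$. The vector field $y\,\partial_i$ fixes $f(x)$, so by equivariance $y\,\partial_iP\in I'_x$ for all $P\in I_x$. Thus $P\otimes y\mapsto y\,\partial_iP$ induces a map $I\otimes f^*\OO(1)\to R$. By minimality of $k$, there is an $i$ with $\partial_iI\not\subset f^*M_{k-1}$. For this $i$ the map is nonzero, because $I'\subset f^*M_k$. Its image has degree at least $e-\tau_1$. Hence $e-\tau_1\leq3\tau_1\dim V_k$, which gives the claim.
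\end{proof}

We also need Halphen's bound \cite{GP}; see \cite{MS} for singular curves. It states that an integral curve of degree $\gamma>k(k-1)$ in $\PP^3$ that lies on no surface of degree less than $k$ has arithmetic genus at most $\gamma^2/2k+\gamma(k-4)/2+1$.

\begin{proof}[Proof of Theorem \ref{thm-P3}]
Let $K=\epsilon d^{1/12}$ for a small absolute constant $\epsilon>0$. Suppose that $d$ is large and $\nu>e/(Kd)$. All implied constants below are independent of $\epsilon$ and $d$. We have $L=\OO(j)$ with $j$ of order $d$, the number $w$ has order $d^2$, and $t/\tau=O(Kd^2)$.

We show that in cases (1) and (2) of Proposition \ref{prop-cases}, the hypothesis of Lemma \ref{lem-derivative} holds with $k=O(K^2)$. Then $\sqrt d=O(K^6)=O(\epsilon^6\sqrt d)$, which is false for small $\epsilon$. We then exclude case (3).

\textbf{Case 1.} By \eqref{eq-HN}, $I_L\neq0$. The greatest common divisor of its generic fiber has some degree $k\geq1$ and spans a line subbundle $\mathcal P\subset V_k\otimes\OO_C$. We have $I_L=\mathcal P\otimes I''$ with $I''\subset V_{j-k}\otimes\OO_C$. Both factors have nonpositive slopes, so both have slopes at least $-\tau\geq-\tau_1$.

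If $\mathcal P\not\subset f^*M_k$, then $I''\subset f^*M_{j-k}$. This gives $I''\cdot V_k\subset I_L$, contradicting the existence of a common factor. So $\mathcal P\subset f^*M_k$. A surface of degree $k\leq j$ imposes at least $kj^2/6$ conditions on $V_j$, so $k=O(K)$ by \eqref{eq-HN}.

\textbf{Case 2.} Here $\Sigma\cdot H^2=O(e/d)$. The curve $\Gamma$ has degree $\gamma=O(Kd)$ and genus greater than $2w$, so also $d=O(\gamma)$. By Halphen's bound, $\Gamma$ lies on a surface of degree $k=O(K^2)$.

Harder--Narasimhan filtrations commute with finite pullback, so we may pass to covers of $C$, dividing all degrees by the degree of the cover. We may thus assume that $\Gamma$ is the whole general fiber of $\Sigma$. A general plane cuts on $\Sigma$ a cycle of degree $\gamma$ over $C$ and of $H$-degree $O(e/d)$. On a further cover, one of its components gives a section of $\Sigma$ of $H$-degree $O(e/d^2)$. Such sections are dense in $\Sigma$.

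Choose at most $\dim V_k$ of these sections that impose independent conditions on $V_k$ and cut out exactly the forms vanishing on $\Gamma$. Evaluating along them shows that these forms make up a nonzero subbundle of $f^*M_k$ of degree at least $-O(k^4e/d^2)\geq-\tau_1$.

\textbf{Case 3.} Since $\yY$ is invariant, the images in $\bar\gG$ of the vector fields on $\PP^3$ lie in $\gG$. Hence $\gG=\bar\gG$, and $\Lambda$ is a quotient of $f^*T_{\PP^3}$. As $T_{\PP^3}(-1)$ is globally generated, $\delta>\deg\Lambda\geq e$. But Proposition \ref{prop-surface} and \eqref{eq-hodge} give $\delta\leq64\,H\cdot L\leq128\,et/C^2<e$, a contradiction.

We conclude that $\nu\leq\epsilon^{-1}d^{-13/12}e$ for large $d$. The remaining degrees are covered by enlarging $c$, since $\nu\leq de$ always holds.
\end{proof}

\end{document}
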